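\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Stable Existence of Lagrangian Fillings from Generating Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Seidel isomorphism is the only stable obstruction to Lagrangian fillings with trivial stable Gauss map. A closed Legendrian $\Lambda$ in $J^1\bR^n$ has a generating family linear at infinity that satisfies the Seidel isomorphism with local coefficients if and only if the product of $\Lambda$ with some closed simply connected manifold has an embedded exact filling of this kind. In particular, $\Lambda$ has a generating family with the homology of the unknot if and only if, for large $m$, the spun $\Lambda\times S^m$ has a filling that projects to $S^m$ by a homotopy equivalence.
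\end{abstract}

\maketitle

\section{Introduction}

Generating families reduce many questions about Legendrians in 1-jet bundles, and about Lagrangian cobordisms between them, to finite dimensional Morse theory \cite{Chaperon,Chekanov,EG,JT}. Sabloff--Traynor \cite{ST} proved that if a generating family of a Legendrian extends over an embedded exact Lagrangian filling, then it computes the homology of the filling. This is the counterpart of the Seidel isomorphism in Legendrian contact homology \cite{Ekholm,DR}. Li \cite{Li} then showed that every filling with trivial stable Gauss map carries a generating family linear at infinity. More recently, Courte--Shende \cite{CS} classified tame generating families in terms of sheaves of spectra.

Much less is known about the passage from these invariants back to fillings. Generating families linear at infinity, and augmentations of Legendrian knots, always come from immersed fillings \cite{BST,PR}. The general existence theorems for embedded Lagrangians that we know of either need a loose negative end \cite{EM} or do not prescribe the Legendrian boundary \cite{EGL}. Ekholm--Honda--K\'alm\'an \cite[Question 8.9]{EHK} asked whether an augmentation that is compatible with the Seidel isomorphism must come from an embedded filling. Etg\"u \cite{Etgu} gave counterexamples. Gao--Rutherford \cite{GR} found others by using local coefficients, and Golovko \cite{Golovko} extended their obstruction to spherical spuns.

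In this paper we show that, for generating families, the Seidel isomorphism with local coefficients becomes sufficient after taking a product with spheres. Fillings will always be embedded and exact. For a closed manifold $P$, we write $\Lambda\times P\subset J^1(\bR^n\times P)$ for the product of $\Lambda$ with the zero section. The Seidel condition in the statement is a homological condition on a generating family and makes no reference to a filling; see Definition \ref{def:seidel}.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset J^1\bR^n$, $n\geq1$, be a nonempty closed Legendrian. The following are equivalent.
\begin{enumerate}
\item $\Lambda$ has a generating family $f$ linear at infinity, supported in some domain $V$, that satisfies the Seidel condition.
\item For some closed simply connected manifold $P$, the Legendrian $\Lambda\times P$ has a filling $L$ whose stable Gauss map is null homotopic.
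\item For all sufficiently large $m$, the Legendrian $\Lambda\times S^3\times S^m$ has such a filling.
\end{enumerate}
Given $f$ and $V$ as in $(1)$, the filling in $(3)$ can be chosen homotopy equivalent to $V\times S^3\times S^m$, and with a generating family that extends a stabilization of $f$. The factor $S^3$ can be omitted if the Whitehead groups of the components of $V\times V$ vanish.

Given $L$ as in $(2)$, the homotopy fibre of $L\to P$ has the homotopy type of a finite complex, and $V$ can be chosen in this homotopy type.
\end{theorem}

\begin{remark}
The standard open embedding $\bR^n\times S^m\subset\bR^{n+m}$ identifies $\Lambda\times S^m$ with the spherical spun of $\Lambda$. So the theorem produces fillings of Legendrians in standard contact Euclidean space.
\end{remark}

When $V$ is a ball, no local coefficients appear. We then obtain a characterization of stably slice Legendrians by ordinary generating family homology.

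\begin{corollary}\label{cor:slice}
A nonempty closed Legendrian $\Lambda\subset J^1\bR^n$ has a generating family linear at infinity with $GH_*(f;\bZ)\cong\bZ$ if and only if, for some $m\geq 2$, or equivalently for all large $m$, the spun $\Lambda\times S^m$ has a filling $L$ such that $L\to S^m$ is a homotopy equivalence. If $\Lambda$ is diffeomorphic to $S^n$ and $m$ is large, this filling is diffeomorphic to $D^{n+1}\times S^m$.
\end{corollary}

When $V$ is disconnected, we obtain a stable Whitney trick. The mixed homology $GH_*(f_i,f_j)$ below is the generating family version of the Floer homology of two fillings. It is recalled in Appendix \ref{sec:app}.

\begin{corollary}\label{cor:disjoin}
Let $\Lambda_1,\dots,\Lambda_r\subset J^1\bR^n$ be disjoint closed Legendrians with simply connected fillings $L_i$ whose stable Gauss maps are null homotopic. Let $f_i$ be the generating families that these fillings induce by Proposition \ref{prop:support}. If $GH_*(f_i,f_j)=0$ for all $i\neq j$, then for large $m$ the Legendrians $\Lambda_i\times S^m$ have pairwise disjoint fillings homotopy equivalent to $L_i\times S^m$. In particular this holds if every two-component link $\Lambda_i\cup\Lambda_j$ is split.
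\end{corollary}

We now give the definitions. A function $f(x,u)$, regarded as a family parametrized by $x\in M$, is a generating family for $\Lambda\subset J^1M$ if $\partial_uf$ vanishes transversely and $(x,u)\mapsto(x,\partial_xf,f)$ maps the zero set diffeomorphically onto $\Lambda$. Generating families for Lagrangians in cotangent bundles are defined in the same way.

We identify the symplectization of $J^1M$ with $T^*(M\times\bR_{>0})$ by $(x,\xi,z;s)\mapsto(x,s;s\xi,z)$. A filling of $\Lambda$ is an embedded Lagrangian $L$ such that, for some $s_+$, the part $s\leq s_+$ is compact, the part $s\geq s_+$ is the cone over $\Lambda$, and the canonical 1-form has a primitive on $L$ equal to $sz$ on this cone. Its stable Gauss map $L\to U/O$ compares $TL$ with the cotangent fibres.

\begin{definition}
A domain is the interior $V$ of a compact smooth codimension zero submanifold of some $\bR^d$. It may be disconnected. A function $f(x,q,t)$ on $\bR^n\times\bR^d\times\bR$ is linear at infinity and supported in $V$ if $f=t$ outside a compact subset of $\bR^n\times V\times\bR$.
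\end{definition}

After a linear change of the fibre coordinates, every generating family linear at infinity is supported in a ball. A smaller support records more information.

\begin{definition}\label{def:seidel}
Let $f$ be supported in $V$. Write $u=(q,t)$ and $N=d+1$. Let $Z=\bR^n\times(V\times\bR)^2$, let $\Delta=\{u=u'\}\subset Z$, and let $\delta_f(x,u,u')=f(x,u)-f(x,u')$. For a local system $A$ of abelian groups on $V\times V$, put
$$GH_i(f;A)=H_{i+N}(Z,\{\delta_f>0\};A).$$
The Seidel map is the composition of the inclusion and the Thom isomorphism,
$$GH_i(f;A)\longrightarrow H_{i+N}(Z,Z\setminus\Delta;A)\cong H_i(V;A),$$
where on the right $A$ is restricted to the diagonal. We say that $f$ satisfies the Seidel condition if this map is an isomorphism for all $i$ and $A$. Equivalently, $H_*(Z\setminus\Delta,\{\delta_f>0\};A)=0$ for all $A$.
\end{definition}

\begin{remark}\label{rem:excision}
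For constant $A$, one may compute $GH_*(f;A)$ with $\bR^d$ in place of $V$. Indeed, over any open set of $(x,q,q')$ on which $q$ (respectively $q'$) avoids the support of $f-t$, the flow of $\partial_t$ (respectively $-\partial_{t'}$) shows that the pair is acyclic, and Mayer--Vietoris applies. Up to a degree shift, $GH_*(f;\bZ)$ is therefore the homological version of the total generating family cohomology of \cite{ST}.
\end{remark}

The main step is the implication $(1)\Rightarrow(3)$. We start with a family $F(b,u)$ that describes an immersed filling, add a sphere to the base, and put
$$G(b,v,u)=F(b,u)+\langle\nabla H_b(v),\psi(u)\rangle,\qquad v\in S^m.$$
Here $\psi$ embeds the fibre in $\bR^{m+1}$, and $H_b$ is the support function of a convex body. Double points of the resulting Lagrangian are critical points of
$$F(b,u)-F(b,u')+H_b(\psi(u)-\psi(u')).$$
We choose $\psi$ so that all pairs of points outside a thin neighbourhood of the diagonal are nearly equidistant. Varying the convex body then makes an essentially arbitrary compactly supported change in this function. Its critical points can thus be removed by the $s$-cobordism theorem, and the Seidel condition supplies the $h$-cobordism.

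A linear coupling to a sphere, which confines double points to pairs whose difference is parallel to $v$, appears in OpenAI's counterexample to the nearby Lagrangian conjecture \cite{OpenAI}, and we took that idea from there. The implication $(2)\Rightarrow(1)$ adapts the Morse--Bott argument of \cite{ST} and the doubling construction of Abouzaid--Courte--Guillermou--Kragh \cite{ACGK} and Li \cite{Li}.

\begin{remark}
Some stabilization is needed to realize the homotopy type $V$; see Proposition \ref{prop:taubes}. We do not know an example that satisfies $(1)$ and has no filling at all. Our lower bound on $m$ depends on $f$ and not only on $n$.
\end{remark}

\section{Proof of the Theorem}

\subsection{The Seidel map}
Throughout, $P$ is a closed simply connected manifold, $M=\bR^n\times P$, and $\cV\to P$ is a smooth fibre bundle whose fibre is a domain $V$. Nontrivial bundles are needed only for $(2)\Rightarrow(1)$.

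We regard functions on $E=\bR^n\times\cV\times\bR\times\bR^l$ as families parametrized by $M$, with fibre variable $u=(q,t,y)$ and fibre dimension $N$. Put $Z=E\times_ME$. Supports, difference functions and Seidel maps are defined as before, with local systems on $\cV\times_P\cV$. The vertical tangent bundle is orientable because $P$ is simply connected.

If $f$ generates an embedded Legendrian, the critical points of $\delta_f$ with value zero form a Morse--Bott copy of the Legendrian inside $\Delta$. The other critical points correspond to Reeb chords \cite{ST}. On noncompact manifolds we use the usual deformation lemmas of Morse theory, after checking the Palais--Smale condition for a complete metric.

\begin{lemma}\label{lem:stab}
The Seidel maps of $f(x,q,t)$ and of $f(x,q,t)+|y|^2$ are isomorphic.
\end{lemma}

\begin{proof}
Let $Z$ and $\Delta$ be the spaces associated with $f$. In the coordinates $e=y-y'$ and $e'=y+y'$, the stabilized difference function is $\delta_f+e\cdot e'$, and the stabilized diagonal is $\Delta\times\{e=0\}$. Forgetting $e'$ maps the open set $\{\delta_f+e\cdot e'>0\}$ onto $\{\delta_f>0\}\cup\{e\neq0\}$ with convex fibres, hence by a homotopy equivalence. So both pairs in the definition of the Seidel map are multiplied by $(\bR^l,\bR^l\setminus0)$.
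\end{proof}

\begin{lemma}\label{lem:high}
Let $I=(0,\infty)$ or $[s_-,\infty)$. Let $F:I\times E\to\bR$ be equal to $sg(x,u)$ for $s\geq s_+$, and suppose that $F-h(s)(t+|y|^2)$ is bounded on $\{s\leq s_+\}$ for some continuous $h>0$. Let $\Phi:I\times Z\to\bR$ be continuous with $\Phi-\delta_F$ bounded. Assume that $\{\Phi>a'\}\subset\{\Phi>a\}$ is a homotopy equivalence whenever $a'>a\geq a_0$. Then for large $a$ the projection and the inclusion
$$\{\delta_g>0\}\longleftarrow C_a=\{s\geq s_+,\ s\delta_g>a\}\longrightarrow\{\Phi>a_0\}$$
are homotopy equivalences.
\end{lemma}

\begin{proof}
For $a>0$ the fibres of the projection are half lines. So it is an equivalence, as are the inclusions between the sets $C_a$.

Deform $I\times Z$ by moving $s$ linearly to $\max(s,s_+)$, while adjusting $t$ so that $h(s)(t-t'+|y|^2-|y'|^2)$ stays constant. This deformation fixes $\{s\geq s_+\}$ and changes $\Phi$ by a bounded amount. For a large constant $c$ we obtain maps
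$$C_{a+3c}\longrightarrow\{\Phi>a+2c\}\longrightarrow C_{a+c}\longrightarrow\{\Phi>a\},$$
in which both compositions of two consecutive maps are homotopic to inclusions. These inclusions are equivalences, so all three maps are equivalences.
\end{proof}

\begin{definition}
A generating family $F:\bR_{>0}\times E\to\bR$ of a filling is admissible, with end $f$, if $f(x,q,t)$ is supported in $\cV$ and the following conditions hold.
\begin{itemize}
\item $F=s(f+|y|^2)$ for large $s$.
\item There is a continuous $h>0$ such that, over every compact interval of values of $s$, the function $F-h(s)(t+|y|^2)$ is bounded, and $|\partial_tF|+|\partial_yF|$ has a positive lower bound outside a compact set.
\end{itemize}
\end{definition}

Let $L$ be a filling of $\Lambda\times P$, and let $L_0$ be the homotopy fibre of $L\to P$. By Gromov's theorem \cite{Gromov}, $L$ has no closed component. Hence each component has a section over $P$, and $L_0\to L$ is a bijection on components and an isomorphism on fundamental groups. A generating family of $L$ determines a map $L\to\cV$ over $P$, and therefore a map $L_0\to V$.

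\begin{proposition}\label{prop:seidel}
Let $F$ be an admissible generating family, with end $f$, of a filling $L$ of $\Lambda\times P$. Let $f_0$ be the restriction of $f$ to a point of $P$. Then $f_0$ is a generating family for $\Lambda$. For every local system $A$ on $\cV\times_P\cV$ there is an isomorphism
$$H_*(L_0;A)\cong GH_*(f_0;A)$$
under which the Seidel map is induced by $L_0\to V$. It comes from a zigzag of chain maps that are natural in $A$.
\end{proposition}

\begin{proof}
The first claim holds because $\Lambda\times P\to P$ is a submersion. Put $g=f+|y|^2$. Choose $s_-<s_+$ so that $L$ is empty for $s\leq s_-$ and $F=sg$ on a neighbourhood of $\{s\geq s_+\}$. Let $T=[s_-,\infty)\times Z$. Give it a complete product metric in which $s\partial_s$ and the coordinate vectors of $t,t',y,y'$ have unit length.

Since $L$ is an embedded Lagrangian, the critical set of $\delta_F$ is a Morse--Bott copy of $L$ at level zero. The Palais--Smale condition holds over compact $s$-intervals by admissibility. It holds for $s\geq s_+$ at nonzero levels because $s\partial_s\delta_F=\delta_F$. The restriction of $\delta_F$ to $\{s=s_-\}$ has no critical points, so we may use flows tangent to this boundary. Thus Lemma \ref{lem:high} applies with $\Phi=\delta_F$ and $a_0=0$. It shows that the inclusion at $s=s_+$,
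\begin{equation}\label{eq:end}
(Z,\{\delta_g>0\})\longrightarrow(T,\{\delta_F>0\}),
\end{equation}
is an equivalence.

The pair on the right retracts onto its part $s\leq s_+$. On that part, the levels $\delta_F\leq-\epsilon$ can be pushed up to $-\epsilon$, using the inward field $-\partial_s$ along $s=s_+$. For small $\epsilon$, the only critical points in $\{|\delta_F|\leq\epsilon\}$ of $\delta_F$ and of its restriction to the boundary are the Morse--Bott manifolds $L$ and $\partial L$. So if $\cN\to L$ is the positive bundle of the Hessian, the exponential map
\begin{equation}\label{eq:thom}
(D\cN,S\cN)\longrightarrow(T,\{\delta_F>0\})
\end{equation}
is an isomorphism on homology with any local coefficients.

The Hessian is nondegenerate on the normal bundle of $L$, which has rank $2N$. It vanishes on the rank $N$ subbundle tangent to the diagonal. Hence $\cN$ has rank $N$ and projects isomorphically to the normal bundle of the diagonal. This identifies the Seidel map of $g$ with the map induced by $L\to\cV$.

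Finally we pass to homotopy fibres over $P$. The maps \eqref{eq:end} and \eqref{eq:thom} remain homology isomorphisms. Otherwise the lowest nonzero relative homology group of the fibres would survive in the Serre spectral sequence, since $P$ is simply connected. For $\epsilon$ smaller than the length of every Reeb chord of $\Lambda$, the set $\{\delta_g>0\}$ retracts fibrewise onto $\{\delta_g\geq\epsilon\}$. The latter is a fibre bundle over $P$: along $\{\delta_g=\epsilon\}$ the derivative of $\delta_g$ in the fibres is bounded below, while in a local trivialization its derivative along $P$ is bounded. So the homotopy fibre of the left side of \eqref{eq:end} is the pair associated with $f_0+|y|^2$. The homotopy fibre of $(D\cN,S\cN)$ is a Thom pair over $L_0$. Lemma \ref{lem:stab} finishes the proof.
\end{proof}

\subsection{Generating families with prescribed support}
We need a version of Li's theorem with control on the support. It uses the homotopy lifting property in the following form.

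\begin{theorem}[Chekanov \cite{Chekanov}, Chaperon \cite{Chaperon}; see {\cite[Theorem 4.1.1]{EG}} and {\cite[Section 2.4]{Li}}]\label{thm:lift}
Let $X$ be a manifold and let $f:X\times\bR^k\to\bR$ be a generating family linear at infinity for a Legendrian immersion $\iota$. Let $\varphi$ be the end of a compactly supported contact isotopy of $J^1X$. Then $\varphi\circ\iota$ has a generating family $f+\mathfrak q+e$ on $X\times\bR^k\times\bR^{k'}$, where $\mathfrak q$ is a nondegenerate quadratic form on $\bR^{k'}$ and $e$ has compact support.
\end{theorem}

Note that $V\times\bR^k$ is diffeomorphic to a domain homotopy equivalent to $V$.

\begin{proposition}\label{prop:support}
Let $L$ be a filling of a closed Legendrian in $J^1M$ with null homotopic stable Gauss map, and let $j:L\to\cV$ be a smooth map over $P$. For all large $k$, the filling $L$ has an admissible generating family, with $l=0$ and with $\cV\times\bR^k$ in place of $\cV$, such that the induced map $L\to\cV$ is homotopic to $j$.
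\end{proposition}

\begin{proof}
Let $L$ be conical for $s\geq s_+$, and choose $s_+<s_1<s_2<s_3$. By the theorem of Giroux \cite{Giroux} and Latour \cite{Latour}, the null homotopy of the Gauss map gives a germ of generating family for the Legendrian lift of $L$. Say its fibre is $\bR^{k_1}$. Extend $j$ to the domain of the germ, and add the square of the fibrewise distance from $q$ to $j$. We obtain a germ $F_1$ on $X=\bR_{>0}\times\bR^n\times\cV\times\bR^{k_1}$ whose critical locus $\Sigma\cong L$ projects to $\cV$ by $j$. From now on we restrict everything to $s<s_3$, making all choices uniformly on $s\leq s_3$.

\emph{Doubling.} Let $\beta:X\to[0,1]$ be a cut-off function that equals $1$ near $\Sigma$, is supported in the domain of $F_1$, has compact support over $s\leq s_3$, and has $1/2$ as a regular value. Cut off $F_1$ outside a neighbourhood of the support of $\beta$. Let $D:\bR\to\bR$ equal $t$ outside a compact set and have exactly two critical points, both nondegenerate, with values $0$ and $1$. Assume that $-1$ is the only nonpositive critical value of $D'$. Put
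$$F_2=t+\zeta(t)F_1+\beta\cdot\big(\epsilon D(t/\epsilon)-t\big),$$
where $\zeta$ has compact support, equals $1$ near $0$, and satisfies $|\zeta'|\sup|F_1|<1$.

Outside the support of the last term, $\partial_tF_2>0$. On that support, the derivative in the remaining fibre variables is $\partial F_1+O(\epsilon)\partial\beta$. For small $\epsilon$ it vanishes only on $\Sigma$. So $F_2$ generates the lift of $L$ together with its Reeb translate by $\epsilon$. By the choice of $\beta$ and $D$, the function $\partial_tF_2$ vanishes transversely. Hence $F_2$, regarded as a family over $X$ with fibre $\bR$, also generates an immersed Legendrian $\widehat L\to J^1X$.

\emph{Separating the copies.} Let $\lambda(s)$ be nonincreasing, constant for $s\leq s_2$, and equal to $\epsilon$ near $s_3$. Replace the upper copy by the translate of the lower copy by the 1-jet of $\lambda$. The two copies are disjoint where $\lambda$ is constant, because $L$ is embedded. On the conical part, an intersection would give two points of the Legendrian boundary whose heights satisfy $z'-z=\lambda'(s)$ and $s(z'-z)=\lambda(s)$. This is impossible since $\lambda'\leq0<\lambda$. The set of such $\lambda$ is convex. Therefore a compactly supported contact isotopy fixes the lower copy and, over $s\leq s_2$, moves the upper copy so that the two fronts are separated by a constant level $z_0$.

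By the fragmentation lemma \cite{Banyaga}, the end of this isotopy is a product of ends of compactly supported contact isotopies $\varphi_r$, each lying over an open set $O$ of the base on which $\cV$ is trivial. Over $O$ we have $J^1X=J^1O\times T^*(V\times\bR^{k_1})$. If $\varphi_r$ multiplies the contact form by $c_r$, it lifts to the contact isotopy
$$(a,q,p)\longmapsto(\varphi_r(a),q,c_r(a)p),\qquad a\in J^1O.$$
The lift preserves $\{p=0\}$ and moves only a compact part of $\widehat L$. We cut it off away from the trace of that part and apply Theorem \ref{thm:lift} over $X$.

The resulting function $F_2+\mathfrak q+e$, regarded again as a family over $M\times(0,s_3)$, generates the two separated copies. The map from the critical locus to $\cV$ has changed only by a homotopy. We may add any number of squares to $\mathfrak q$. Cut off $F_2-t$ far out in the variables of $\mathfrak q$, where $d\mathfrak q$ dominates, and take $t+\mathfrak q$ as the new coordinate $t$. This gives a generating family $F_3$ which, over $s\leq s_2$, equals $t$ outside a compact set.

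\emph{Removing the upper copy.} For $s\leq s_2$, the number $z_0$ is a regular value of $F_3$ on every fibre. So there is a compactly supported vertical vector field $Y$ with $\partial_sF_3+dF_3(Y)=0$ near $\{F_3=z_0\}$. Integrate $\partial_s+Y$ starting from small $s$, where $F_3=t$. We obtain a compactly supported fibrewise diffeomorphism $\Psi$, isotopic to the identity, which maps $\{t<z_0\}$ onto $\{F_3<z_0\}$ and satisfies $F_3\circ\Psi=t$ for $t$ near $z_0$. Define $F_4=F_3\circ\Psi$ for $t\leq z_0$ and $F_4=t$ for $t\geq z_0$. Then $F_4$ generates $L$ over $s\leq s_2$.

\emph{The conical end.} Choose a nondecreasing function $\nu:\bR_{>0}\to(0,s_2)$ that is the identity for $s\leq s_1$ and is constant for large $s$. Put
$$F(x,s,u)=\frac{s}{\nu(s)}F_4(x,\nu(s),u).$$
On the conical part of the critical locus we have $\partial_s(F_4/s)=0$. It follows that $F$ generates all of $L$. After rescaling $t$, it is admissible.
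\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ in Theorem \ref{thm:main}]
First choose a homotopy equivalence from $L$ to a domain $V'$. Apply Propositions \ref{prop:support} and \ref{prop:seidel} to the trivial bundle $P\times V'$. Let $\pi$ be the fundamental group of a component of $V'$. Let $A$ be the local system $\bZ[\pi]$ on this component, extended by zero and pulled back by the first projection of $V'\times V'$.

The function $\delta_{f_0}$ has compact critical set and satisfies the Palais--Smale condition. So $GH_*(f_0;A)$ is computed by a finite complex of finitely generated free $\bZ[\pi]$-modules. By Proposition \ref{prop:seidel}, this complex is equivalent to the chain complex of the universal cover of the corresponding component of $L_0$. Since $\pi$ is finitely presented, Wall's finiteness criterion \cite{Wall} shows that $L_0$ is homotopy equivalent to a finite complex.

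We now use the open fibre smoothing theorem of Casson--Gottlieb \cite{CG}. It says that a fibration over a closed manifold, whose fibre is homotopy equivalent to a finite complex, is fibre homotopy equivalent to a smooth fibre bundle whose fibre is an open regular neighbourhood of that complex in a Euclidean space. It gives a bundle $\cV\to P$, whose fibre is a domain $V\simeq L_0$, and a homotopy equivalence $j:L\to\cV$ over $P$. Apply the two propositions again, this time to $j$. The inclusion $V\to\cV$ is bijective on $\pi_0$ and $\pi_1$, so every local system on $V\times V$ extends to $\cV\times_P\cV$. The map $L_0\to V$ is a homotopy equivalence. Hence $f_0$ satisfies the Seidel condition.
\end{proof}

\subsection{A generating family with bounded fibre}
We turn to the construction of fillings. Fix a generating family $f$ for $\Lambda$ supported in $V$, and rescale $q$ so that $V\subset(-1,1)^d$. Choose a smooth function $h>0$ with $h(s)=1/s$ for small $s$ and $h(s)=s$ for $s\geq1$. With $y\in\bR^3$, put
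$$\phi=f-t,\qquad g=f+|y|^2,\qquad F=h(s)(t+|y|^2)+s\phi .$$
Thus $F=sg$ for $s\geq1$.

We change the fibre coordinates so that the fibre is bounded and $F$ is steep near its boundary. Write $V=\{\varrho<0\}$, where $\varrho:\bR^d\to\bR$ is smooth and has no critical values in $[-\epsilon,0]$. Let $\alpha:V\to[0,\infty)$ be a smooth function of $\varrho$ that vanishes for $\varrho\leq-\epsilon$, has positive derivative for $\varrho>-\epsilon$, and tends to infinity at $\partial V$. With $\omega(\tau)=\tan(\pi\tau/2)$, substitute
$$t=\kappa(x,q,\tau)=\omega(\tau)+(|x|^2+\alpha(q))\tau,\qquad y_i=\omega(\eta_i).$$
This is a fibrewise diffeomorphism. From now on, unless we say otherwise, the fibre variable is
$$u=(q,\tau,\eta)\in\Omega=V\times(-1,1)^4\subset(-1,1)^N,\qquad N=d+4,$$
and we write $w=u-u'$. Note that $\partial_\tau\kappa=\omega'(\tau)+|x|^2+\alpha(q)\geq1$ is a proper function of $(x,q,\tau)$. Also, $\omega^2$ has positive second derivative, and its first derivative is proper.

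Call a diagonal matrix \emph{pinched} if its entries are positive and the ratio of any two is at most $2$. A pinched matrix $D$ satisfies $\xi\cdot D\xi\geq\frac12|\xi||D\xi|$.

\begin{lemma}\label{lem:model}
There are $R_0,r_0>0$ with the following properties.
\begin{enumerate}
\item[(a)] On every set $\{|\partial_uF|\leq\lambda\}$, the point $(x,u)$ stays in a compact subset of $\bR^n\times\Omega$, and $s$ is bounded away from zero.
\item[(b)] On every set $\{|w|\geq r,\ |d\delta_F|\leq\lambda,\ \partial_s\delta_F=0\}$ with $r>0$, the coordinate $s$ is bounded.
\item[(c)] The function $|\partial_uF|$ of $(x,s,u)$ has no critical value in $[R_0,\infty)$.
\item[(d)] Suppose that $0<|w|\leq r_0$, and that $\rho$ is a function of $w$ with $|\nabla\rho(w)|\geq R_0$ and $\nabla\rho(w)=Dw$ for a pinched matrix $D$. Then $(x,s,u,u')$ is not a critical point of $\delta_F+\rho$.
\end{enumerate}
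\end{lemma}

\begin{proof}
(a) We have $\partial_\tau F=h\,\partial_\tau\kappa+s\,\partial_\tau\phi$ and $\partial_{\eta_i}F=h\cdot(\omega^2)'(\eta_i)$. Here $\phi$ has compact support in $(x,q,\tau)$, and $h$ has a positive lower bound and tends to infinity as $s\to0$. The claim follows.

(b) Suppose that $s\to\infty$ along a sequence in this set. By (a), a subsequence of $(x,u,u')$ converges. The limit is a critical point of $\delta_g$ with value zero and $u\neq u'$. This is impossible because $\Lambda$ is embedded.

(c) Write $p=\partial_uF$, and consider a sequence of critical points of $|p|^2$ with $|p|\to\infty$. Differentiating in $\eta$ gives $\eta=0$. If $(x,q,\tau)$ stays in a compact set, then along a subsequence $s\to\infty$ or $s\to0$. In the first case $p=s\partial_ug$, and in the second $p=s^{-1}\partial_u\kappa+s\partial_u\phi$. In both cases $\partial_s|p|^2\neq0$. If $(x,q,\tau)$ leaves every compact set, then eventually
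$$|p|^2=h^2\big(\tau^2|\nabla\alpha|^2+(\omega'(\tau)+|x|^2+\alpha)^2\big).$$
Differentiating in $\tau$, $x$ and $q$ gives successively $\tau=0$, $x=0$ and $\nabla\alpha=0$. These equations define a compact set, a contradiction.

(d) Otherwise there is a sequence of such critical points with $w\to0$ and $|p|\to\infty$. The critical point equations are
\begin{equation}\label{eq:crit}
dF(x,s,u)=dF(x,s,u'),\qquad p=\partial_uF(x,s,u)=-Dw .
\end{equation}
The first gives $\eta=\eta'$, and then the second gives $\eta=0$. Moreover
\begin{equation}\label{eq:angle}
p\cdot w\leq-\tfrac12|p||w| .
\end{equation}

Suppose first that $(x,q,\tau)$ stays in a compact set. We may assume that $(x,u)$ converges, that $w/|w|\to\xi$, and that $s\to\infty$ or $s\to0$.

If $s\to\infty$, then \eqref{eq:crit} says that $g$ and $dg$ take the same values at $(x,u)$ and $(x,u')$. In the limit, $\partial_\xi g=0$ and $d(\partial_\xi g)=0$. Since $\partial_ug$ vanishes transversely, the second equation forces $\partial_ug\neq0$. Then \eqref{eq:angle} gives $\partial_\xi g<0$, a contradiction.

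If $s\to0$, equality of the $s$-derivatives reads $\delta_\kappa=s^2\delta_\phi$. So $\partial_\xi\kappa=0$ in the limit. But $sp\to\partial_u\kappa\neq0$, and \eqref{eq:angle} gives $\partial_\xi\kappa<0$, a contradiction.

Now suppose that $(x,q,\tau)$ leaves every compact set. Then $\phi$ vanishes near both points. The $\tau$-component of $p$ is positive, so $\tau<\tau'$. Equality of the $x$-derivatives then gives $x=0$. The remaining equations are
\begin{equation}\label{eq:outer}
\begin{gathered}
\omega'(\tau)+\alpha(q)=\omega'(\tau')+\alpha(q'),\qquad \tau\nabla\alpha(q)=\tau'\nabla\alpha(q'),\\
q'-q=h\tau D_q^{-1}\nabla\alpha(q),
\end{gathered}
\end{equation}
where $D_q$ is the $q$-block of $D$. If $\tau\nabla\alpha(q)=0$, then $q=q'$. Otherwise $q$ lies in the collar $\{\varrho>-\epsilon\}$, where $|\nabla\varrho|$ is bounded below, and $q'-q$ makes an angle of at most $\pi/3$ with $\tau\nabla\varrho(q)$. For small $w$, Taylor's formula for $\varrho$ then gives $\tau(\alpha(q')-\alpha(q))\geq0$.

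Since $\omega'$ is strictly increasing in $|\tau|$, the first equation of \eqref{eq:outer} now fails if $0\leq\tau<\tau'$ or $\tau<\tau'\leq0$. So $\tau<0<\tau'$. Then $\tau\to0$, and hence $q$ tends to $\partial V$. But then $\nabla\alpha(q)\cdot\nabla\alpha(q')>0$, which contradicts the second equation of \eqref{eq:outer}.
\end{proof}

\subsection{Cancelling critical points}
Assume now that $f$ satisfies the Seidel condition. Let $Q=S^3$. If the Whitehead groups of the components of $V\times V$ vanish, we also allow $Q$ to be a point. Put $B=\bR^n\times Q\times\bR_{>0}$, pull $F$ back to $B\times\Omega$, and fix $R=2R_0$.

We use the $s$-cobordism theorem in the following form.

\begin{lemma}\label{lem:scob}
Let $W$ be a connected manifold of dimension at least $6$. Let $\Phi:W\to[a_0,a_1]$ be a Morse function with $\partial W=\Phi^{-1}\{a_0,a_1\}$ that satisfies the Palais--Smale condition for a complete metric. Suppose that all critical points are interior and have index and coindex at least $3$. If the Morse complex over $\bZ[\pi_1W]$ is acyclic and has zero Whitehead torsion, then $\Phi$ can be changed on a compact subset of the interior so that it has no critical points.
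\end{lemma}

\begin{proof}
There are finitely many critical points. By the index assumption, both ends are connected and have the fundamental group of $W$. The usual proof \cite{Kervaire,Milnor} consists of finitely many births, rearrangements of critical values, compactly supported isotopies of attaching spheres in level sets, and cancellations. By the Palais--Smale condition, the gradient trajectories through a compact set stay in a compact subset of $W$. So each step changes the function and its gradient only on a compact set. Compactness of the level sets is not otherwise used.
\end{proof}

\begin{proposition}\label{prop:cancel}
There is a smooth function $\theta(b,u,u')$ on $B\times[-1,1]^N\times[-1,1]^N$ such that
$$\delta_F+R|w|+\theta$$
has no critical points on $\{u\neq u'\}\subset B\times\Omega\times\Omega$. The function $\theta$ vanishes for small $|w|$, and depends only on $w$ when $b$ is outside a compact subset of $B$.
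\end{proposition}

\begin{proof}
We first omit the factor $Q$. Let $X=\{u\neq u'\}\subset\bR^n\times\bR_{>0}\times\Omega\times\Omega$. Choose a smooth nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(0)=0$, with $\chi>0$ on $(0,\infty)$, and with $\chi=1$ on $[r_0,\infty)$. For $c\geq0$ put
$$\Phi_c=\delta_F+R|w|+c\chi(|w|).$$
This function is smooth on $X$ and extends continuously by zero to the diagonal. By Lemma \ref{lem:model}(d), its critical points satisfy $|w|>r_0$. So they do not depend on $c$, and they form a compact set by parts (a) and (b). Fix $c_0$ so that all critical values of $\Phi=\Phi_{c_0}$ are greater than $2$. Choose $a>2$ above all of them, and put $W=\{1\leq\Phi\leq a\}$.

\emph{The Palais--Smale condition.} Use the product of $ds^2/s^2$, complete metrics on the two copies of $V$, and the Euclidean metric in the original coordinates $x,t,t',y,y'$. Consider a sequence along which $c$ is bounded, $\Phi_c$ stays in a compact subset of $(0,\infty)$, and $|d\Phi_c|\to0$. In the original coordinates,
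$$\partial_t\Phi_c=h+s\,\partial_t\phi+O(1/\partial_\tau\kappa),\qquad\partial_y\Phi_c=2hy+O(1).$$
So $(x,u)$ stays in a compact set and $s$ stays away from zero. The same holds for $(x,u')$.

Suppose that $s\to\infty$. Then $\delta_g$ and $d\delta_g$ are $O(1/s)$. The points therefore lie within $O(1/s)$ of the Morse--Bott critical manifold of $\delta_g$ in the diagonal. Hence $w=O(1/s)$ and $\delta_g=O(1/s^2)$, which gives $\Phi_c\to0$, a contradiction. Thus a subsequence converges.

\emph{The homology of $W$.} The value $1$ is regular for all $\Phi_c$ with $c\geq c_0$, and $\partial_c\Phi_c$ is bounded. So the increasing sets $\{\Phi_c>1\}$ move by an isotopy, and the inclusions between them are homotopy equivalences. Their union is $X$. Hence $\{\Phi>1\}\to X$ is a homotopy equivalence.

Lemma \ref{lem:high} applies to $\Phi$ with $a_0=a$. Let $Z$ and $\Delta$ be the spaces associated with $g$, so that $X=\bR_{>0}\times(Z\setminus\Delta)$. For every local system $A$ on $V\times V$ we obtain
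$$H_*(W,\Phi^{-1}(a);A)\cong H_*(X,\{\Phi>a\};A)\cong H_*(Z\setminus\Delta,\{\delta_g>0\};A).$$
The last group vanishes by the Seidel condition and Lemma \ref{lem:stab}.

\emph{Fundamental groups.} As in \eqref{eq:crit}, every critical point of $\Phi$ has $\eta=\eta'=0$. The Hessian in these six variables has the form
$$c_1(\eta-\eta')\cdot(\eta+\eta')+c_2|\eta-\eta'|^2,\qquad c_1>0,$$
and so has signature $(3,3)$. After a $C^2$-small compactly supported perturbation, $\Phi$ is therefore Morse with all indices and coindices at least $3$. It follows that $W\to\{\Phi\geq1\}\simeq X$ is bijective on $\pi_0$ and $\pi_1$. The same holds for $X\to V\times V$, because the diagonal has codimension $N\geq4$. So the Morse complex of each component of $W$ is acyclic over the group ring of its fundamental group.

\emph{Cancellation.} If $Q$ is a point, the torsion vanishes by assumption. If $Q=S^3$, pull $\Phi$ back to $W\times S^3$ and perturb it near the critical set by a height function on $S^3$. The torsion is multiplied by the Euler characteristic of $S^3$ \cite{KS}, so it vanishes. Lemma \ref{lem:scob} gives a compactly supported function $e$ on $X\times Q$ such that $\Phi_{c_0}+e$ has no critical points.

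Choose $r\in(0,r_0)$ such that $e$ is supported in $\{|w|>r\}$. Let $\tilde\chi$ be a smooth nondecreasing function that equals $\chi$ on $[r,\infty)$ and is constant near zero. Put $\theta=c_0(\tilde\chi(|w|)-\tilde\chi(0))+e$. By Lemma \ref{lem:model}(d), this creates no critical points in $\{|w|\leq r\}$.
\end{proof}

\subsection{Realization by convex bodies}
By a \emph{support function} we mean a smooth function $H$ on $\bR^{m+1}\setminus0$, positively homogeneous of degree one, whose Hessian is positive definite on the tangent spaces of $S^m$. Then $\nabla H|_{S^m}$ parametrizes the boundary of a strictly convex body. For $Y\neq0$, the function $v\mapsto\langle\nabla H(v),Y\rangle$ on $S^m$ has exactly two critical points $\pm Y/|Y|$, and its value at $Y/|Y|$ is $H(Y)$.

The next lemma realizes the function $R|w|+\theta$, up to a constant and a small error, outside a neighbourhood of the diagonal.

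\begin{lemma}\label{lem:convex}
Let $\theta$ be as in Proposition \ref{prop:cancel}. There is $r_1\in(0,r_0]$ such that the following holds for all large $k$ and all $m\geq2(2k+1)^N+N$. There are an embedding $\psi:[-1,1]^N\to\bR^{m+1}$ and a smooth family of support functions $H_b$, independent of $b$ outside a compact subset of $B$, with
$$H_b(\psi(u)-\psi(u'))=\rho_k(w)+\theta_k(b,u,u')\qquad(u\neq u').$$
The functions $\rho_k$ and $\theta_k$ do not depend on $m$, and they have the following properties.
\begin{enumerate}
\item[(a)] $\theta_k=0$ for $|w|\leq r_1$. For all $w\neq0$ we have $|\nabla\rho_k(w)|\geq R_0$, and $\nabla\rho_k(w)=Dw$ for a pinched matrix $D$.
\item[(b)] As $k\to\infty$, $d(\rho_k+\theta_k)\to d(R|w|+\theta)$ uniformly on $\{|w|\geq r_1\}$.
\item[(c)] $H_b(d\psi_u\xi)=R_k|\xi|$ for a constant $R_k\geq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z=(e^{iu_1},\dots,e^{iu_N})\in\bC^N$ and
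$$\sigma(u,u')=(z-z',\ z\otimes z-z'\otimes z').$$
The second component is the symmetric product of $z-z'$ and $z+z'$. So it determines $z+z'$ smoothly when $z\neq z'$. Thus $\sigma$ is an embedding away from the diagonal, and it vanishes exactly on the diagonal. We can therefore write
$$\theta(b,u,u')=\Theta(b,\sigma(u,u')),$$
where $\Theta$ is smooth, is independent of $b$ outside a compact set, and $\Theta(b,\cdot)$ is supported in a fixed compact set that does not contain $0$.

Consider the trigonometric polynomial
$$K(w)=\prod_{j=1}^N\cos^{2k}(w_j/2)=\sum_{|\nu_j|\leq k}c_\nu e^{i\nu\cdot w},\qquad c_\nu=\prod_{j=1}^N4^{-k}\binom{2k}{k+\nu_j}.$$
Put $\epsilon=k^{-N}$ and
$$\psi(u)=\Big(\big(\sqrt{c_\nu/2}\;e^{i\nu\cdot u}\big)_\nu,\ \epsilon u,\ 0\Big)\in\bR^{m+1}.$$
The distance $\mu(w)=|\psi(u)-\psi(u')|$ satisfies $\mu^2=1-K(w)+\epsilon^2|w|^2$. Since $|w_j|\leq2$, we have $1-k|w|^2/4\leq K\leq e^{-k|w|^2/4}$. Hence
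\begin{equation}\label{eq:mu}
\frac{|w|^2}{|w|^2+4/k}\leq1-e^{-k|w|^2/4}\leq\mu^2\leq(k/4+\epsilon^2)|w|^2 .
\end{equation}
There are linear maps $\Pi_1,\Pi_2$ on $\bR^{m+1}$ that send $\psi(u)-\psi(u')$ to $w$ and to $\sigma(u,u')$ respectively. The map $\Pi_2$ uses only modes with $|\nu_j|\leq2$, for which $1/c_\nu=O(k^{N/2})$. So $\|\Pi_2\|^2=O(k^{N/2})$. Define
$$H_b(Y)=k^N|Y|+R\big(|\Pi_1Y|^2+\epsilon^2|Y|^2\big)^{1/2}+|Y|\,\Theta\big(b,\Pi_2Y/|Y|\big).$$
On the tangent spaces of $S^m$, the Hessian of the first term is $k^N$ times the identity, and that of the second is nonnegative. The Hessian of the third is $O(k^{N/2})$, uniformly in $b$ and $m$. So $H_b$ is a support function for large $k$. The required formula holds with
$$\rho_k=k^N\mu+R(|w|^2+\epsilon^2\mu^2)^{1/2},\qquad\theta_k=\mu\,\Theta(b,\sigma/\mu).$$

For (a), note that $|\sigma|\leq C|w|$. By \eqref{eq:mu}, $|\sigma|/\mu\leq C(|w|^2+4/k)^{1/2}$. So $\theta_k$ vanishes for $|w|\leq r_1$ if $r_1$ is small and $k$ is large. Next,
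$$\partial_j(\mu^2)=kK\tan(w_j/2)+2\epsilon^2w_j .$$
Therefore $\partial_j\rho_k=a_1w_j+a_2\tan(w_j/2)$, where $a_1,a_2$ are independent of $j$, with $a_2\geq0$ and $a_1\geq R(|w|^2+\epsilon^2\mu^2)^{-1/2}$. For $0<|w_j|\leq2$, the quotient $2\tan(w_j/2)/w_j$ lies in $[1,2]$. So $\nabla\rho_k=Dw$ with $D$ pinched. By \eqref{eq:mu}, $|\nabla\rho_k|\geq a_1|w|\geq R/2=R_0$ for large $k$.

For (b), on $\{|w|\geq r_1\}$ both $K$ and $dK$ decay exponentially in $k$, and $k^N\epsilon^2\to0$. Hence $\mu\to1$ and $k^Nd\mu\to0$ uniformly, and (b) follows.

For (c), put $u-u'=r\xi$, divide by $r$, and let $r\to0^+$. Then $\mu/r\to(k/4+\epsilon^2)^{1/2}|\xi|$. So $\rho_k/r\to R_k|\xi|$ for a constant $R_k\geq R$.
\end{proof}

\subsection{Construction of the filling}
A Lagrangian with a generating family has null homotopic stable Gauss map \cite{Giroux,Latour}, and $(3)\Rightarrow(2)$ is immediate. The next statement therefore completes the proof of Theorem \ref{thm:main}.

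\begin{theorem}\label{thm:exist}
Let $f$ be a generating family for $\Lambda$, supported in $V$, that satisfies the Seidel condition. Let $Q$ be as above and let $P=Q\times S^m$. For all large $m$, the Legendrian $\Lambda\times P$ has a filling $L$ with an admissible generating family whose end is the pullback of $f$. The induced map $L\to V\times P$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
With $\psi$ and $H_b$ from Lemma \ref{lem:convex}, define a family over $B\times S^m$ by
$$G(b,v,u)=F(b,u)+J(b,v,u),\qquad J=\langle\nabla H_b(v),\psi(u)\rangle .$$
The function $J$ and its derivatives are bounded. By Lemma \ref{lem:model}(a), the critical locus $\Sigma=\{\partial_uG=0\}$ is compact over every set $\{s\leq\mathrm{const}\}$.

\emph{Transversality.} Suppose that $\partial_uG$ does not vanish transversely at a point of $\Sigma$. Then, for some $\xi\neq0$, this point is critical for
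$$\partial_\xi G=\partial_\xi F+\langle\nabla H_b(v),d\psi_u\xi\rangle .$$
After changing the sign of $\xi$ if necessary, the $v$-derivative gives $v=d\psi_u\xi/|d\psi_u\xi|$. Along the section defined by this formula, $\partial_\xi G=\partial_\xi F+R_k|\xi|$ by Lemma \ref{lem:convex}(c). Hence $d(\partial_\xi F)=0$. Differentiating Lemma \ref{lem:convex}(c) in $\xi$, we see that the equation $\partial_uG=0$ reads $\partial_uF=-R_k\xi/|\xi|$. So $R_k$ is a critical value of $|\partial_uF|$. This contradicts Lemma \ref{lem:model}(c).

\emph{Embeddedness.} A double point of the Lagrangian generated by $G$ is a critical point of
$$\delta_G=\delta_F+\langle\nabla H_b(v),Y\rangle,\qquad Y=\psi(u)-\psi(u')\neq0 .$$
After exchanging $u$ and $u'$ if necessary, we have $v=Y/|Y|$. Restricting $\delta_G$ to this section shows that $(b,u,u')$ is a critical point of $\delta_F+\rho_k+\theta_k$.

There is no such point with $|w|<r_1$, by Lemmas \ref{lem:convex}(a) and \ref{lem:model}(d). Suppose there are such points with $|w|\geq r_1$ for arbitrarily large $k$. By Lemma \ref{lem:convex}(b), $d\delta_F$ is bounded at these points. Moreover $\partial_s\delta_F=0$ whenever $s$ is large, since then $\theta_k$ is independent of $b$. By Lemma \ref{lem:model}(a) and (b), a subsequence converges. The limit is a critical point of $\delta_F+R|w|+\theta$, contrary to Proposition \ref{prop:cancel}. We fix $k$ so large that there are no double points. This choice works for all $m$ allowed in Lemma \ref{lem:convex}.

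\emph{The conical end.} For large $s$, the function $J$ is independent of $b$. Let $\zeta$ be a cut-off function equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. For large $S$, put $G'=F+\zeta(s/S)J$. On $\{s\geq S\}$ we have
$$G'/s=g+s^{-1}\zeta(s/S)J,\qquad\partial_sG'=g+S^{-1}\zeta'(s/S)J .$$
As $S\to\infty$, both converge to $g$ with all derivatives in $(x,v,u)$, uniformly in $s\geq S$. So for each $s\geq S$ the critical locus lies in the compact set $\{|\partial_ug|\leq1\}$, is cut out transversely, and is $C^1$-close to that of $g$. The corresponding slice of the Lagrangian is $C^1$-close to $\Lambda\times P$, and is therefore embedded. For $s\geq2S$ we have $G'=sg$. Hence $G'$ generates a filling $L$ of $\Lambda\times P$.

In the original fibre coordinates, $\partial_tJ=O(1/\partial_\tau\kappa)$ and $\partial_yJ=O(1)$. So $G'$ is admissible with end $f$.

\emph{The homotopy type.} The estimates just made also apply to $G$. So both $L$ and $\Sigma$ retract onto their common part $\{s\leq S\}$. By Lemma \ref{lem:convex}(c), the transpose of $d\psi_u$ maps the convex body of $H_b$ onto the round ball of radius $R_k$. Therefore $\Sigma$ projects properly onto
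$$U=\{|\partial_uF|\leq R_k\}\subset B\times\Omega,$$
and each fibre is a point or a sphere of dimension $m-N\geq2$. By Smale's Vietoris theorem \cite{Smale}, the map $\Sigma\to U$ is bijective on $\pi_0$ and $\pi_1$.

The function $|\partial_uF|$ has no critical values in $[R_k,\infty)$. It is proper on $\{s\leq2\}$ and linear in $s$ on $\{s\geq1\}$. A descending flow that is parallel to $-\partial_s$ on $\{s\geq2\}$ therefore retracts $B\times\Omega$ onto $U$. Thus $L\to V$, and hence $L_0\to V$, is bijective on $\pi_0$ and $\pi_1$.

Every local system on $V$ is the restriction of one on $V\times V$. By Proposition \ref{prop:seidel} and the Seidel condition, $L_0\to V$ is an isomorphism on homology with all local coefficients. So it is a homotopy equivalence, and so is $L\to V\times P$.
\end{proof}

\appendix
\section{The Case of Legendrian Spheres and Links}\label{sec:app}
We deduce the two corollaries and give an example.

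\begin{proof}[Proof of Corollary \ref{cor:slice}]
Suppose that $GH_*(f;\bZ)\cong\bZ$, and let $V$ be a ball in which $f$ is supported. At a point of the critical manifold $\Lambda\subset\Delta$, take a small disk tangent to the positive space of the Hessian of $\delta_f$. It meets $\Delta$ once transversely, and its boundary lies in $\{\delta_f>0\}$. So the Seidel map is onto $H_*(V;\bZ)=\bZ$, and hence is an isomorphism. All local systems on $V\times V$ are constant, so $f$ satisfies the Seidel condition. Theorem \ref{thm:exist} applies with $Q$ a point.

Conversely, suppose that $L\to S^m$ is a homotopy equivalence. Then so is the inclusion of a sphere $\{\mathrm{pt}\}\times S^m$ in the conical end. Along this sphere, $TL$ is the product of a fixed Lagrangian plane with the tangent space of the zero section of $T^*S^m$. So the stable Gauss map of $L$ is null homotopic. Theorem \ref{thm:main} gives a generating family that satisfies the Seidel condition with $V$ contractible.

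Finally, let $\Lambda\cong S^n=D^n_+\cup D^n_-$. Both inclusions $D^n_\pm\times S^m\to L$ are homotopy equivalences. For large $m$, the relative $h$-cobordism theorem identifies the compact part of $L$ with $D^{n+1}\times S^m$.
\end{proof}

For generating families $f_i,f_j$ with the same fibre $\bR^N$, the mixed homology is
$$GH_*(f_i,f_j)=H_{*+N}\big(\bR^n\times\bR^N\times\bR^N,\{f_i(x,u)>f_j(x,u')\};\bZ\big).$$
Up to a degree shift, it is unchanged when a Legendrian isotopy of the link is lifted to the generating families, because zero remains a regular value of the difference; compare \cite{JT}. It vanishes when there are no Reeb chords between $\Lambda_i$ and $\Lambda_j$. So it vanishes if the link is split, meaning Legendrian isotopic to a link whose two parts have disjoint projections to $\bR^n$.

\begin{proof}[Proof of Corollary \ref{cor:disjoin}]
Here $f_i$ is obtained by applying Proposition \ref{prop:support}, with $P$ a point, to a homotopy equivalence from $L_i$ to a domain. We choose the same fibre dimension for all $i$. Then $f_i$ is supported in a domain $V_i\simeq L_i$, and it satisfies the Seidel condition by Proposition \ref{prop:seidel}.

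Translate the $V_i$ so that their closures are disjoint. Then $f=t+\sum_i(f_i-t)$ generates $\bigcup_i\Lambda_i$ and is supported in $V=\bigcup_iV_i$. By Remark \ref{rem:excision}, the Seidel condition over the simply connected component $V_i\times V_j$, $i\neq j$, is the vanishing of $GH_*(f_i,f_j)$. Theorem \ref{thm:exist} applies with $Q$ a point. The components of the resulting filling are the required disjoint fillings.
\end{proof}

\begin{proposition}\label{prop:taubes}
There is a Legendrian $\Lambda\subset J^1\bR^3$ that has no contractible filling, although it has a generating family satisfying the Seidel condition with $V$ a ball. In particular, for large $m$ the spun $\Lambda\times S^m$ has a filling homotopy equivalent to $S^m$.
\end{proposition}

\begin{proof}
Let $Y$ be the Poincar\'e homology sphere and let $Y_0$ be the complement of an open ball in $Y$. Then $Y_0\times[0,1]$ is a parallelizable acyclic 4-manifold with boundary $Y\#(-Y)$. By \cite[Section 4]{EGL}, it has an exact Lagrangian embedding with Legendrian boundary in the standard 8-ball. After a small perturbation, its completion misses a closed ray from the origin of $\bC^4$. The complement of this ray is the symplectization of $J^1\bR^3$. So we obtain an acyclic filling of a Legendrian $\Lambda\cong Y\#(-Y)$.

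The stable Gauss map of this filling is null homotopic, because the filling is acyclic and $U/O$ is a simple space. Propositions \ref{prop:support} and \ref{prop:seidel}, with $\cV$ a point, give the generating family. On the other hand, $Y\#(-Y)$ bounds no smooth contractible 4-manifold, by a theorem of Taubes \cite{Taubes}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, arXiv:2011.13178.

\bibitem{Banyaga} A.~Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem{BST} F.~Bourgeois, J.~Sabloff and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{CG} A.~Casson and D.~Gottlieb, \emph{Fibrations with compact fibres}, Amer. J. Math. \textbf{99} (1977).

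\bibitem{Chaperon} M.~Chaperon, \emph{On generating families}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem{Chekanov} Yu.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. \textbf{30} (1996).

\bibitem{CS} S.~Courte and V.~Shende, \emph{A topological classification of generating functions}, arXiv:2606.00687.

\bibitem{DR} G.~Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\bR$ and applications}, Quantum Topol. \textbf{7} (2016).

\bibitem{Ekholm} T.~Ekholm, \emph{Rational SFT, linearized Legendrian contact homology, and Lagrangian Floer cohomology}, Perspectives in analysis, geometry, and topology, Birkh\"auser, 2012.

\bibitem{EHK} T.~Ekholm, K.~Honda and T.~K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. \textbf{18} (2016).

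\bibitem{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020), arXiv:1510.01287.

\bibitem{EG} Y.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2 \textbf{186} (1998).

\bibitem{EM} Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{Etgu} T.~Etg\"u, \emph{Nonfillable Legendrian knots in the 3-sphere}, arXiv:1701.08144.

\bibitem{GR} H.~Gao and D.~Rutherford, \emph{Non-fillable augmentations of twist knots}, arXiv:2103.03951.

\bibitem{Giroux} E.~Giroux, \emph{Formes g\'en\'eratrices d'immersions lagrangiennes dans un espace cotangent}, Lecture Notes in Math. \textbf{1416}, Springer, 1990.

\bibitem{Golovko} R.~Golovko, \emph{On non-geometric augmentations in high dimensions}, arXiv:2211.01965.

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

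\bibitem{JT} J.~Jordan and L.~Traynor, \emph{Generating family invariants for Legendrian links of unknots}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{Kervaire} M.~Kervaire, \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}, Comment. Math. Helv. \textbf{40} (1965).

\bibitem{KS} K.~W.~Kwun and R.~H.~Szczarba, \emph{Product and sum theorems for Whitehead torsion}, Ann. of Math. \textbf{82} (1965).

\bibitem{Latour} F.~Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un cotangent}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991).

\bibitem{Li} W.~Li, \emph{Existence of generating families on Lagrangian cobordisms}, arXiv:2308.05727.

\bibitem{Milnor} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{OpenAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

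\bibitem{PR} Y.~Pan and D.~Rutherford, \emph{Augmentations and immersed Lagrangian fillings}, arXiv:2006.16436.

\bibitem{ST} J.~Sabloff and L.~Traynor, \emph{Obstructions to Lagrangian cobordisms between Legendrians via generating families}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem{Smale} S.~Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. \textbf{8} (1957).

\bibitem{Taubes} C.~H.~Taubes, \emph{Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. \textbf{25} (1987).

\bibitem{Wall} C.~T.~C.~Wall, \emph{Finiteness conditions for CW complexes II}, Proc. Roy. Soc. London Ser. A \textbf{295} (1966).

\end{thebibliography}
\end{document}
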